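\documentclass{amsart}

\usepackage{hyperref}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\w}{\operatorname{w}}
\newcommand{\defl}{\mathrel{\mathop:}=}

\begin{document}

\title[The sharp H\"older exponent for Heisenberg groups]{Trees, homeomorphisms and the sharp H\"older exponent for Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

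\begin{abstract}
We prove that a $2/3$-H\"older map from a quasi-convex metric space with trivial first Lipschitz homology into the first Heisenberg group factors through a tree, while for every smaller exponent there is a locally H\"older homeomorphism from $\R^3$ onto this group. More generally, a locally $\alpha$-H\"older homeomorphism from $\R^{2n+1}$ onto the $n$th Heisenberg group exists if and only if $\alpha < (n+1)/(n+2)$. This solves Gromov's H\"older equivalence problem for all Heisenberg groups and disproves the conjecture that the best exponent is $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{tree} we mean a metric space in which two distinct points are joined by exactly one arc. A map $\varphi : X \to Y$ \emph{factors through a tree} if it is a composition of continuous maps $X \to T \to Y$ with $T$ a tree. Let $\He^n$ be the Heisenberg group of dimension $2n+1$ with its Carnot-Carath\'eodory metric $d_\cc$. Z\"ust \cite[Theorem~1.3]{Z} proved the following statement for $\alpha > \frac23$. We show that it persists at the critical exponent.

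\begin{thm}
\label{treethm}
Suppose that the metric space $X$ is quasi-convex and that $H_1^{\Lip}(X) = 0$. If $\alpha \geq \frac23$, then every $\alpha$-H\"older map $\varphi : X \to (\He^1,d_\cc)$ factors through a tree.
\end{thm}

The range of exponents cannot be enlarged, since Wenger and Young \cite{WY} constructed for every $\alpha < \frac23$ an $\alpha$-H\"older map from a disc to $\He^1$ that does not factor through a tree. We also obtain the exact range for the criterion of \cite[Theorem~1.2]{Z} on planar maps with vanishing signed areas, see Corollary~\ref{planarcor}.

Behind these results lies Gromov's H\"older equivalence problem \cite{G}, which asks for which $\alpha$ there is a locally $\alpha$-H\"older homeomorphism from $\R^{2n+1}$ to $\He^n$. The identity has exponent $\frac12$, and Gromov proved that $\alpha$ is at most
\[
\alpha_n \defl \frac{n+1}{n+2} \,,
\]
even for embeddings of an $(n+1)$-ball. Other proofs are in \cite{BKP,HS}. The conjectured bound, for homeomorphisms as well as for such embeddings, was $\frac12$. The maps in \cite{WY} include proper maps $\R^3 \to \He^1$ of degree one with exponent close to $\frac23$, but they are far from injective. Recently Schikorra \cite{Sch} used convex integration to embed the $(n+1)$-ball in $\He^n$ with some exponent $\alpha > \frac12$ when $n \geq 3$. An appendix to that paper discusses an approach for discs in $\He^1$, described there as unverified. For homeomorphisms no exponent above $\frac12$ seems to have been known for any $n$. We show that Gromov's upper bound is the right one.

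\begin{thm}
\label{homeothm}
Let $n \geq 1$ and $0 < \alpha < \alpha_n$. Then there is a locally $\alpha$-H\"older homeomorphism $h : \R^{2n+1} \to (\He^n,d_\cc)$. Its inverse is locally H\"older continuous with some positive exponent.
\end{thm}

The map $h$ conjugates an expanding map to a dilation, as in Shub's work \cite{Sh}, and its exponent is governed by the Lipschitz constant of the expanding map. To make this constant small we fit a dilation to a handle decomposition. This is a quantitative version of the fitted diffeomorphisms of Smale and of Shub and Sullivan \cite{SS}. From \cite{WY} we take the key observation that the dimension of the cell containing a point can drop only a bounded number of times under iteration, so that no estimates are needed at those steps. Triangulations with horizontal skeleta were used for filling problems in \cite{G,Yr}.

The critical exponent itself is not attained. In the next statement the integral is the limit of the integrals over the mollifications of $F$, see Section~\ref{holdersec}. For $n=1$ it is a Riemann-Stieltjes integral.

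\begin{thm}
\label{criticalthm}
Let $F : \B^{n+1}(0,1) \to (\He^n,d_\cc)$ be an $\alpha_n$-H\"older map on the closed unit ball. Then
\[
\int_{S^n} F^*\phi = 0
\]
for every smooth $n$-form $\phi$ on $\R^{2n+1}$. In particular, $F$ is not injective on $S^n$.
\end{thm}

Above the critical exponent the relevant Jacobians of $F$ vanish by a scaling estimate. At the critical exponent this estimate only shows that they are bounded. We prove that they vanish by a blow-up argument and a Liouville theorem for Rumin's operator. Theorem~\ref{treethm} then follows from the case $n=1$ and the results of \cite{Z}. Together, the last two theorems give a complete answer to the H\"older problem for these groups.

\begin{cor}
A locally $\alpha$-H\"older homeomorphism $\R^{2n+1} \to (\He^n,d_\cc)$ exists if and only if $\alpha < \frac{n+1}{n+2}$. The same holds for $\alpha$-H\"older embeddings of a $k$-dimensional ball into $(\He^n,d_\cc)$ whenever $n+1 \leq k \leq 2n+1$.
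\end{cor}

\section{Definitions and Preliminaries}

Set $N \defl 2n+1$ and let $\omega = \sum_i dx_i \wedge dy_i$ be the symplectic form on $\R^{2n}$. The group $\He^n$ is $\R^{2n} \times \R$ with the product
\[
(w,z)(w',z') \defl \bigl(w+w',\, z+z'+\tfrac12\omega(w,w')\bigr) \,.
\]
We write $\pi(w,z) \defl w$ and $\delta_r(w,z) \defl (rw,r^2z)$. Left translations, right translations and the dilations $\delta_r$ are all affine maps of $\R^N$. The vector fields and the form
\[
W_v \defl \partial_v + \tfrac12\omega(w,v)\partial_z \quad (v \in \R^{2n}) \,, \qquad Z \defl \partial_z \,, \qquad \theta \defl dz - \tfrac12\omega(w,dw)
\]
are left-invariant, with $\theta(W_v) = 0$, $[W_v,W_{v'}] = \omega(v,v')Z$ and $d\theta = -\omega$.

Let $d_R$ be the distance of the Riemannian metric for which $W_{e_1},\dots,W_{e_{2n}},Z$ are orthonormal. Allowing only curves tangent to $\ker\theta$ gives $d_\cc \geq d_R$. The distance $d_\cc(0,(w,z))$ is comparable to $|w| + |z|^{1/2}$, and $\delta_r$ multiplies $d_\cc$ by $r$. Closed balls $\B(p,r)$ and Hausdorff measures in $\He^n$ refer to $d_\cc$; the volume of $\B(p,r)$ is $cr^{2n+2}$. Lipschitz constants of self-maps of $\He^n$ refer to $d_R$, so that
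\begin{equation}
\label{dilation}
\Lip(\delta_r) = r^2 \quad \text{and} \quad \Lip(\delta_r^{-1}) = r^{-1} \qquad \text{for } r \geq 1 \,.
\end{equation}

The lattice $\Gamma \defl \Z^{2n} \times \frac12\Z$ acts on the left with compact quotient $M$, and for $\lambda \in \N$ the group $\delta_\lambda\Gamma$ has finite index in $\Gamma$. A map $f$ is \emph{$\lambda$-equivariant} if $f(\gamma p) = \delta_\lambda(\gamma)f(p)$ for $\gamma \in \Gamma$, and \emph{equivariant} if this holds with $\lambda = 1$. By compactness, a continuous $\lambda$-equivariant map has bounded $d_\cc$-distance from $\delta_\lambda$, and a locally bi-Lipschitz $\lambda$-equivariant homeomorphism is bi-Lipschitz.

Since $\Gamma$ acts by affine maps, $M$ is a piecewise linear (PL) manifold. An \emph{invariant triangulation} is a triangulation of $\He^n$ by affine simplices that is lifted from a triangulation of $M$. We use basic PL topology as in \cite{RS}, and the following two results.

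\begin{thm}
\label{plthm}
Let $U'$ be a connected PL manifold of dimension $m$ without boundary.
\begin{enumerate}
\item (Disc theorem, \cite[Theorem~3.34]{RS}.) If $e,e' : [-1,1]^m \to U'$ are PL embeddings, then a compactly supported PL homeomorphism of $U'$ carries $e$ either to $e'$ or to $e'$ precomposed with a reflection of the cube.
\item (Engulfing theorem, \cite{St}, \cite[Section~4.2]{Rus}.) Let $P \subset U'$ be a compact polyhedron of dimension $j \leq m-3$, and let $U \subset U'$ be open with $(U',U)$ $j$-connected. Then there is a PL homeomorphism of $U'$, isotopic to the identity with compact support, that maps $P$ into $U$.
\end{enumerate}
\end{thm}

For a subspace $I \subset \R^{2n}$ let $I^\omega$ be its orthogonal with respect to $\omega$. Let $\cP$ be the space of constant $n$-forms $\eta$ on $\R^{2n}$ with $\omega \wedge \eta = 0$. We recall two facts from symplectic linear algebra, see e.g.\ \cite[Lecture~17]{FH}. Multiplication by $\omega$ is an isomorphism from $(n-1)$-forms to $(n+1)$-forms. The space $\cP$ is an irreducible representation of the symplectic group, and is therefore spanned by the forms $dx_1 \wedge \dots \wedge dx_n$, where $(x,y)$ runs through all linear symplectic coordinate systems. We also need the Liouville theorem that a nonnegative function annihilated by a sub-Laplacian on a Carnot group is constant \cite[Section~5.8]{BLU}.

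A metric space is \emph{quasi-convex} if any two points are joined by a curve whose length is at most a fixed multiple of their distance, and $H_1^{\Lip}$ denotes singular Lipschitz homology. For $\alpha$-H\"older functions $f,g$ on $[0,1]$ with $\alpha > \frac12$, Young \cite{Y} showed that $\int f \, dg$ exists, that it differs from $f(0)(g(1)-g(0))$ by at most $C_\alpha$ times the product of the H\"older constants, and that it is continuous under uniform convergence with bounded H\"older constants. For a closed $\alpha$-H\"older curve $c$ in $\R^2$ the winding number function $\w_c$ is integrable, with $\int \w_c = \frac12\int \omega(c,dc)$ \cite[Lemma~2.4]{Z}.

Following \cite{Z}, a map $\varphi : X \to Y$ has \emph{Property} (T) if, whenever $\varphi(x) \neq \varphi(x')$, some third point of $Y$ lies on $\varphi \circ \gamma$ for all curves $\gamma$ from $x$ to $x'$.

\begin{thm}[{\cite[Theorem~1.1 and Proposition~4.1]{Z}}]
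\label{zustthm}
Let $X$ be quasi-convex with $H_1^{\Lip}(X) = 0$, and let $\varphi : X \to Y$ be $\alpha$-H\"older with $\alpha > \frac12$.
\begin{enumerate}
\item If $\varphi$ has Property (T), then it factors through a tree.
\item Property (T) holds if and only if $\int_{S^1} g_1 \circ \varphi \circ \gamma \, d(g_2 \circ \varphi \circ \gamma) = 0$ for all Lipschitz maps $\gamma : S^1 \to X$ and $g_1,g_2 : Y \to \R$.
\item For $Y = \R^2$ it holds if and only if $\w_{\varphi \circ \gamma} = 0$ almost everywhere for all such $\gamma$.
\end{enumerate}
\end{thm}

\section{Construction of the homeomorphism}

The dilation $\delta_\lambda$ has Lipschitz constant $\lambda^2$. The main step towards Theorem~\ref{homeothm} is to replace it with a homeomorphism whose iterates stretch at a rate close to $\lambda^{1/\alpha_n}$ and contract at a rate independent of $\lambda$.

\begin{prop}
\label{mainprop}
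There is a constant $C_0 \geq 1$, depending only on $n$, with the following property. For every $\lambda \in \N$ there are a $\lambda$-equivariant homeomorphism $g$ of $\He^n$ and a constant $C_\lambda \geq 1$ such that for all $k \in \N$,
\[
\Lip(g^k) \leq C_\lambda \bigl(C_0\lambda^{1/\alpha_n}\bigr)^k \,, \qquad \Lip(g^{-k}) \leq C_\lambda C_0^k \,.
\]
\end{prop}

Throughout this section, constants denoted by $C$ or $c$ do not depend on $\lambda$.

\subsection{Almost horizontal skeleta}

We first move the simplices of a triangulation so that few small balls are needed to cover them.

\begin{prop}
\label{skeletonprop}
There are an invariant triangulation $K$, an invariant subdivision $K_1$ of $K$, and equivariant homeomorphisms $\psi_\lambda$ of $\He^n$, $\lambda \in \N$, such that:
\begin{enumerate}
\item $\psi_\lambda$ is affine on each simplex of $K_1$ and $d_\cc(\psi_\lambda(p),p) \leq C$ for all $p$.
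\item For each $j$-simplex $\sigma$ of $K$, the set $\psi_\lambda(\sigma)$ is covered by at most $C\lambda^{j/\alpha_n}$ balls of radius $2/\lambda$.
\end{enumerate}
\end{prop}

For $p = (w,z)$ and $p' = (w',z')$ write $p \perp p'$ if $z' - z = \frac12\omega(w,w')$. This relation is reflexive, symmetric, left-invariant and affine in each argument, and it implies $d_\cc(p,p') = |w-w'|$. A set is \emph{horizontal} if its points are pairwise related. The affine hull of a horizontal set is again horizontal. We denote the $j$-skeleton of $K$ by $K^j$.

\begin{lem}
\label{graphlem}
If $n=1$, there are an invariant triangulation $K$ and an equivariant PL homeomorphism $\psi$ that maps each edge of $K$ to a finite union of horizontal segments.
\end{lem}

\begin{proof}
We use homeomorphisms of the following type. Split the coordinates of $\R^3$ into two groups $(u,t)$. Let $D$ be a box and let $\beta$ be half the distance to $\R^3 \setminus D$ in the maximum norm. Given a PL map $a(t)$ with values in the $u$-space, let $a_\beta(u,t)$ be obtained by truncating each coordinate of $a(t)$ to $[-\beta(u,t),\beta(u,t)]$. Since $a_\beta$ is $\frac12$-Lipschitz in $u$,
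\begin{equation}
\label{shear}
(u,t) \mapsto (u + a_\beta(u,t),t)
\end{equation}
is a PL homeomorphism supported in $D$. Each modification below is made for one representative of an orbit and then transported by $\Gamma$.

Take a fine invariant triangulation and perturb its vertices equivariantly, so that the edges at any vertex project under $\pi$ to nondegenerate segments with distinct directions. Translate a vertex to $0$. The edges at $0$ then lie on the graph $z = k(w)$ of a positively homogeneous PL function. Apply \eqref{shear} with $(u,t) = (z,w)$, $a = -k$ and a small box around $0$. This makes the edges horizontal near the vertices, and each edge remains a polygonal graph over its projection.

Cut the remaining non-horizontal segments into short pieces. After a left translation, a rotation about the $z$-axis and possibly the map $(x,y,z) \mapsto (x,-y,-z)$, a given piece runs from $(-\epsilon,0,-b)$ to $(\epsilon,0,b)$ with $b > 0$. Assign to it the box $D = [-\epsilon,\epsilon]^2 \times [-2b,2b]$. Boxes belonging to the same edge are separated by vertical planes, and the pieces have positive distance from the other edges. So if the pieces are short, the interiors of the boxes are disjoint and each meets the $1$-skeleton only in its own piece.

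Consider the planar polygon that goes from $(-\epsilon,0)$ to $(0,-r)$, then $m$ times counterclockwise around the square with vertices $(0,\pm r)$, $(\pm r,0)$, and then to $(\epsilon,0)$. Along its horizontal lift $z$ increases strictly, in total by $\epsilon r + 2mr^2$. Choose $m$ and $0 < r < \epsilon$ so that this equals $2b$. The piece and the lift starting at $(-\epsilon,0,-b)$ are then graphs $w = a_0(z)$ and $w = a_1(z)$ over $[-b,b]$. They have the same endpoints and otherwise lie in the interior of $D$. As all functions involved are PL, for a large integer $l$ we have
\[
\tfrac1l |a_1(z) - a_0(z)| \leq \min\{\beta(a_0(z),z),\beta(a_1(z),z)\} \,.
\]
Take \eqref{shear} with $(u,t) = (w,z)$ and $a = (a_1-a_0)/l$, extended by zero. Since $\beta$ is concave on $D$, the $l$th iterate of this map carries the piece to the lift.
\end{proof}

In higher dimensions we start from a horizontal map that need not be injective.

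\begin{lem}
\label{horizontallem}
For every invariant triangulation $K$ there is an equivariant map $e : K^n \to \He^n$ that sends each simplex of some invariant subdivision affinely onto a horizontal set.
\end{lem}

\begin{proof}
We first check that for finitely many subspaces $S \subset \R^{2n}$ of dimension at most $n$ there is a Lagrangian subspace $\ell = \ell^\omega$ meeting each of them only in $0$. We may assume that all $S$ have dimension $n$ and that the family is closed under $S \mapsto S^\omega$. Let $I \subset I^\omega$ meet all $S$ trivially, with $\dim I < n$. An inclusion $I^\omega \subset I + S$ would give $0 \neq I^\omega \cap S^\omega \subset I$, which is impossible. So some vector of $I^\omega$ lies in none of the spaces $I+S$, and we can add it to $I$ and continue.

Let $e$ be the identity on the vertices. By induction over the orbits of simplices, it suffices to extend $e$ from $\partial\sigma$ to $\sigma$ when $\dim\sigma \leq n$. Let $\rho$ run through the simplices of the subdivision of $\partial\sigma$. The affine hull $A_\rho$ of $e(\rho)$ is horizontal and of dimension at most $n-1$, and $\pi$ is injective on it. After a left translation, $0 \notin \pi(A_\rho)$ for all $\rho$. On $A_\rho$ the coordinate $z$ is then given by a linear function on the span $S_\rho$ of $\pi(A_\rho)$. Choose $\ell$ as above for the spaces $S_\rho$. Every linear function on $S_\rho$ has the form $\omega(\cdot,v)$ with $v \in \ell$, so there is a point $q_\rho \in \ell \times \{0\}$ with $q_\rho \perp p$ for all $p \in A_\rho$.

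Let $b_\rho$ be the barycenter of $\rho$. Triangulate $\partial\sigma \times [0,1]$ by the simplices with vertices
\[
(b_{\rho_0},0),\dots,(b_{\rho_i},0),(b_{\rho_i},1),\dots,(b_{\rho_m},1) \,, \qquad \rho_0 \subsetneq \dots \subsetneq \rho_m \,,
\]
and send $(b_\rho,0)$ to $e(b_\rho)$ and $(b_\rho,1)$ to $q_\rho$. The vertices of each simplex go to pairwise related points. The top $\partial\sigma \times \{1\}$ is mapped into the horizontal subspace $\ell \times \{0\}$, where we cone it off.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{skeletonprop}]
It is enough to arrange (1) together with the following condition.
\begin{enumerate}
\item[(3)] For $j \leq n$, the set $\psi_\lambda(K^j)$ lies within $d_\cc$-distance $1/\lambda$ of a fixed locally finite union $Y_j$ of horizontal simplices of dimension at most $j$.
\end{enumerate}
Indeed, by equivariance only finitely many $\sigma$ matter in (2), and their images stay in a fixed bounded set. For $j \leq n$, condition (3) gives a cover by $C\lambda^j$ balls. For any $j$, the $r$-neighborhood in $d_\cc$ of a $j$-simplex in this bounded set lies in its Euclidean $Cr$-neighborhood and has volume at most $Cr^{2n+1-j}$, if $r \leq 1$. Comparing with the volume of a ball, we see that $C\lambda^{j+1}$ balls suffice for $\psi_\lambda(\sigma)$. Finally, $j+1 \leq j/\alpha_n$ for $j \geq n+1$.

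For $n=1$ take $\psi_\lambda = \psi$ from Lemma~\ref{graphlem}. Let $n \geq 2$, fix any $K$ and put $Y_j \defl e(K^j)$ with $e$ from Lemma~\ref{horizontallem}. We work in $M$ without changing notation. The straight-line homotopy shows that $e$ is homotopic to the inclusion of $K^n$. Let $L$ be a subdivision of $K$ in which all $Y_j$ are full subcomplexes, let $L'$ be its barycentric subdivision, and let $Y_j^+$ be the union of the simplices of $L'$ that meet $Y_j$.

As $\dim M > 2n$, general position gives a PL embedding $e' : K^n \to M$ homotopic to $e$ with $e'(K^j) \subset \operatorname{int} Y_j^+$ for all $j \leq n$. Choose open regular neighborhoods $U_j \subset Y_j^+$ of $e'(K^j)$ with
\[
M = U_{n+1} \supset U_n \supset \dots \supset U_0 \,.
\]
The pair $(U_{j+1},U_j)$ is $j$-connected, because $(K^{j+1},K^j)$ is $j$-connected and $(M,K^n)$ is $n$-connected. Since $n \leq N-3$, we can apply Theorem~\ref{plthm}(2) for $j = n,\dots,0$ in turn, moving the current image of $K^j$ into $U_j$ by a homeomorphism supported in $U_{j+1}$. The composition $\psi$ is PL, is isotopic to the identity, and satisfies $\psi(K^j) \subset Y_j^+$ for all $j \leq n$.

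For a vertex $a$ of $L$ let $r(a)$ be the least $j$ with $a \in Y_j$, or $n+1$ if there is none. For $\epsilon > 0$ let $\Psi_\epsilon$ be the homeomorphism that is affine on the simplices of $L'$ and moves the barycenter of each simplex $\rho$ of $L$ to
\[
\textstyle \sum_a \epsilon^{r(a)}a \big/ \sum_a \epsilon^{r(a)} \,,
\]
where $a$ runs through the vertices of $\rho$. As $\epsilon \to 0$ these maps converge uniformly to a map $\Psi_0$. A simplex of $L'$ that meets $Y_j$ is spanned by the barycenters of a chain $\rho_0 \subset \dots \subset \rho_m$ with $\rho_0 \subset Y_j$, and $\Psi_0$ sends all of them into the face $\rho_m \cap Y_j$. Hence $\Psi_0(Y_j^+) \subset Y_j$.

Lift $\psi$ and $\Psi_\epsilon$ to equivariant maps, the latter preserving every simplex of $L$, and set $\psi_\lambda \defl \Psi_\epsilon \circ \psi$ with $\epsilon = \epsilon(\lambda)$ so small that (3) holds. Then (1) holds for any $K_1$ whose simplices are mapped affinely into simplices of $L'$ by $\psi$.
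\end{proof}

\subsection{Handles}

Fix $K$, $K_1$ and $\psi_\lambda$ as in Proposition~\ref{skeletonprop}. We may assume that $K_1$ subdivides the barycentric subdivision $K'$ of $K$. Every point is a convex combination
\[
p = \sum_{i=0}^N t_i(p)\, b_{\sigma_i} \,, \qquad \sigma_0 \subset \dots \subset \sigma_N \,, \quad \dim\sigma_i = i \,,
\]
of barycenters of simplices of $K$, and the $t_i$ are well defined PL functions. Let $\sigma$ be a $j$-simplex of $K$. Its \emph{dual cell} $\sigma^*$ is the union of the simplices $[b_{\sigma_j},\dots,b_{\sigma_N}]$ with $\sigma_j = \sigma$. Let $O_\sigma$ be the open star of $b_\sigma$ in $K'$, and define the \emph{handle} of \emph{index} $j$
\[
H_\sigma \defl \{p \in O_\sigma : t_j(p) = \max\nolimits_i t_i(p)\} \,.
\]
The handles are compact and cover $\He^n$. The points at which the maximum is attained only once form an open set of full measure, and each of them lies in exactly one handle.

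For each $\sigma$ choose, compatibly with the action of $\Gamma$, affine coordinates $p = (p',p'') \in \R^j \times \R^{N-j}$ in which $b_\sigma = 0$ and $\sigma \subset \R^j \times \{0\}$. As the flag through $\sigma$ varies, the cones spanned by $b'_{\sigma_0},\dots,b'_{\sigma_{j-1}}$ form a simplicial fan covering $\R^j$, and those spanned by $b''_{\sigma_{j+1}},\dots,b''_{\sigma_N}$ form a simplicial fan covering $\R^{N-j}$. Therefore
\[
\kappa_\sigma(p) \defl \Bigl(\sum_{i<j} \frac{t_i}{t_j}\, b'_{\sigma_i} ,\ \sum_{i>j} \frac{t_i}{t_j}\, b''_{\sigma_i}\Bigr)
\]
defines a locally bi-Lipschitz homeomorphism $\kappa_\sigma : O_\sigma \to \R^j \times \R^{N-j}$. It takes $\sigma \cap O_\sigma$ to the first factor and $\sigma^* \cap O_\sigma$ to the second. If $k_\sigma : \R^{N-j} \to \R^j$ is linear on the cones of the second fan and sends $b''_{\sigma_i}$ to $b'_{\sigma_i}$ for $i>j$, then
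\begin{equation}
\label{chart}
\kappa_\sigma(p) = \frac{(p' - k_\sigma(p''),\, p'')}{t_j(p)} \,.
\end{equation}
Since there are finitely many orbits of simplices, the differentials of $\kappa_\sigma$ on $H_\sigma$, taken from the Riemannian to the Euclidean metric, are uniformly bounded together with their inverses. Write $Q(r)$ for the cube $[-r,r]^m$, in whichever dimension $m$ is at hand, and fix $R \geq 1$ such that for all $\sigma$,
\begin{equation}
\label{cubes}
\kappa_\sigma(H_\sigma) \subset Q(R) \qquad \text{and} \qquad t_j > \tfrac12 \ \text{ on } \kappa_\sigma^{-1}(Q(2/R)) \,.
\end{equation}

For $0 < s < 1$ define an equivariant bi-Lipschitz homeomorphism by
\[
\Phi_s(p) \defl \textstyle \sum_i s^i t_i b_{\sigma_i} \big/ \sum_i s^i t_i \,.
\]
It preserves the simplices of $K'$, and in each chart it is a product,
\[
\kappa_\sigma \circ \Phi_s \circ \kappa_\sigma^{-1} = E_{\sigma,s}^{-1} \times E'_{\sigma,s} \,.
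\]
Here $E_{\sigma,s}$ and $E'_{\sigma,s}$ are the PL homeomorphisms that are linear on the cones of the two fans and multiply the generator belonging to $\sigma_i$ by $s^{|i-j|}$. Both tend to $0$ uniformly on bounded sets as $s \to 0$. On $\Phi_s(H_\sigma)$ we have $t_i \leq s$ for $i>j$, and on $\Phi_s^{-1}(H_\sigma)$ we have $t_i \leq s$ for $i<j$. Hence
\begin{equation}
\label{squeeze}
d_R(\Phi_s(p),\sigma) \leq Cs \quad \text{and} \quad d_R(\Phi_s^{-1}(p),\sigma^*) \leq Cs \qquad \text{for } p \in H_\sigma \,.
\end{equation}

\subsection{Crossings}

Fix $\lambda$ and put
\[
f(p) \defl \delta_\lambda(\psi_\lambda(p))\, a \,, \qquad a \in \B(0,1) \,.
\]
This is a $\lambda$-equivariant homeomorphism, affine on the simplices of $K_1$. We choose $a$ so that the image of each open simplex of $K_1$ is transverse to each open simplex of $K'$. Almost every $a$ will do, by Sard's theorem applied to $(p,q) \mapsto \delta_\lambda(\psi_\lambda(p))^{-1}q$ on the countably many products of such simplices.

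Let $\sigma,\tau$ be simplices of $K$. If $\dim\sigma < \dim\tau$, then $f(\sigma) \cap \tau^* = \emptyset$. If both have dimension $j$, we call a point $x \in \sigma \cap f^{-1}(\tau^*)$ a \emph{crossing from $\sigma$ to $\tau$}. Such an $x$ is interior to a $j$-simplex of $K_1$ and $f(x)$ is interior to an $(N-j)$-simplex of $K'$, and each such pair of simplices gives at most one crossing. Let $m_\sigma$ be the total number of crossings from $\sigma$ and $m'_\tau$ the total number of crossings to $\tau$. Then
\begin{equation}
\label{count}
m_\sigma \leq C\lambda^{j/\alpha_n} \,, \qquad m'_\tau \leq C \,.
\end{equation}
Indeed, $f(\sigma)$ is covered by $C\lambda^{j/\alpha_n}$ balls of radius $3$, each of which meets a bounded number of simplices of $K'$. The set $f^{-1}(\tau^*)$ has $d_\cc$-diameter at most $C$, so it meets a bounded number of simplices of $K_1$.

The bounds \eqref{count} are the only quantitative information about $f$ that we use. The bi-Lipschitz constants of the modifications that follow may depend on $\lambda$ in any way. The first modification makes $f$ a product near each crossing.

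Let $V \subset \R^N$ be a linear subspace. Call a continuous germ $G : (\R^N,0) \to (\R^N,0)$ a \emph{$V$-germ} if it maps $V$ into $V$, it is smooth on each of finitely many closed convex polyhedral cones covering $\R^N$, and each of its one-sided differentials at $0$ induces the identity on $V$ and on $\R^N/V$.

\begin{lem}
\label{germlem}
Every $V$-germ is the germ of a bi-Lipschitz homeomorphism of $\R^N$ that preserves $V$ and is supported in an arbitrarily small neighborhood of $0$.
\end{lem}

\begin{proof}
The one-sided differentials of $G - \id$ at $0$ vanish on $V$ and take values in $V$. For small $\epsilon$ they have operator norm at most $\frac18$ with respect to the norm $\epsilon|u| + |v|$ on $V \oplus V^\perp$. In this norm $G - \id$ is $\frac16$-Lipschitz on every ball about $0$ of sufficiently small radius $r$. Let $0 \leq \beta \leq 1$ be a $\frac2r$-Lipschitz function supported in this ball and equal to $1$ near $0$. Then $\beta\,(G-\id)$ is $\frac12$-Lipschitz and maps $V$ into $V$, so $\id + \beta\,(G-\id)$ is as required.
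\end{proof}

\begin{lem}
\label{productlem}
There is a $\lambda$-equivariant bi-Lipschitz homeomorphism $\tilde f$ such that:
\begin{enumerate}
\item $\sigma \cap \tilde f^{-1}(\tau^*) = \sigma \cap f^{-1}(\tau^*)$ whenever $\dim\sigma \leq \dim\tau$.
\item If $x$ is a crossing from $\sigma$ to $\tau$ and $j = \dim\sigma$, then
\[
\kappa_\tau \circ \tilde f \circ \kappa_\sigma^{-1} = a_x \times a'_x \qquad \text{near } \kappa_\sigma(x) \,,
\]
where $a_x$ and $a'_x$ are PL homeomorphisms of $\R^j$ and $\R^{N-j}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y \defl f(x)$, and let $V$ and $W$ be the tangent spaces of $\sigma$ at $x$ and of $\tau^*$ at $y$. Let $S$ be the differential of $f|_\sigma$ at $x$. By transversality $\R^N = SV \oplus W$. Every simplex of $K_1$ at $x$ contains the same $j$-simplex, so for small $u \in V$ and $v \in V^\perp$,
\[
f(x+u+v) = y + S(u + k(v)) + S'(v) \,,
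\]
with positively homogeneous PL maps $k : V^\perp \to V$ and $S' : V^\perp \to W$. As $f$ is a homeomorphism, so is $S'$. Thus $f(x+\cdot) - y = (S \oplus S') \circ G_1$ for a $V$-germ $G_1$.

The one-sided differentials of $\kappa_\sigma$ at $x$ agree on $V$ and map it onto $\R^j \times \{0\}$. By \eqref{chart} their second components agree as well, since the numerator $p''$ is linear and vanishes at $x$. Hence $\kappa_\sigma(x+\cdot) - \kappa_\sigma(x) = L_2 \circ G_2$, where $G_2$ is a $V$-germ and $L_2$ is a linear isomorphism taking $V$ to the first factor and $V^\perp$ to the second.

In the same way, the one-sided differentials of $\kappa_\tau$ at $y$ agree on $W$ and map it onto $\{0\} \times \R^{N-j}$. Their first components agree, since $p' - k_\tau(p'')$ is linear near $y$ and vanishes at $y$. Hence $\kappa_\tau(y+\cdot) - \kappa_\tau(y) = L_3 \circ G_3$, where $G_3$ is a $W$-germ and $L_3$ takes $SV$ to the first factor and $W$ to the second.

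Choose disjoint neighborhoods $U_x$ of the crossings, equivariantly and so small that the following holds. The set $K^j \cap U_x$ lies in $\sigma$, meets no other simplex of $K$ of dimension at most $j$, and equals $(x+V) \cap U_x$. The set $f(U_x)$ meets no dual cell of dimension at most $N-j$ other than $\tau^*$, and there $\tau^*$ coincides with $y+W$. By Lemma~\ref{germlem} we realize $G_1,G_2$, translated to $x$, by homeomorphisms supported in $U_x$, and $G_3$, translated to $y$, by one supported in $f(U_x)$. Put
\[
\tilde f \defl G_3^{-1} \circ f \circ G_1^{-1} \circ G_2 \qquad \text{on } U_x
\]
for one $x$ in each orbit, extend $\lambda$-equivariantly, and let $\tilde f = f$ elsewhere. Since $G_1,G_2$ preserve $\sigma$ and $G_3$ preserves $\tau^*$, the choice of $U_x$ gives (1). In the charts, and up to translations, $\tilde f$ equals $L_3 \circ (S \oplus S') \circ L_2^{-1}$ near $x$. This gives (2).
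\end{proof}

The second modification will give equal sizes to all the strips that pass through a given handle.

\begin{lem}
\label{cubelem}
Let $j,m \geq 1$ and let $e_1,\dots,e_m$ be PL embeddings of the $j$-cube $Q(R)$ into the interior of the $j$-cube $Q(1/R)$ with disjoint images. Then there is a PL homeomorphism $\vartheta$ of $\R^j$, supported in $Q(1/R)$, such that each $\vartheta \circ e_i$ is a similarity of ratio $(4R^2)^{-1}m^{-1/j}$.
\end{lem}

\begin{proof}
Dividing $Q(1/R)$ into $\lceil m^{1/j} \rceil^j$ equal cubes, we find in its interior $m$ disjoint cubes of the required size. For $j=1$ match them in order with the images of the $e_i$ and interpolate. For $j \geq 2$ apply Theorem~\ref{plthm}(1) $m$ times. At the $i$th step we work in the interior of $Q(1/R)$ with the first $i-1$ target cubes removed, which is connected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mainprop}]
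Put $g_0 \defl \Phi_s \circ \tilde f \circ \Phi_s$, and for a crossing $x$ from $\sigma$ to $\tau$ put
\[
e_x \defl E_{\sigma,s} \circ a_x^{-1} \circ E_{\tau,s} \,, \qquad e'_x \defl E'_{\tau,s} \circ a'_x \circ E'_{\sigma,s} \,.
\]
We claim that for small $s$ the following statements hold.
\begin{enumerate}
\item[(a)] If $p \in H_\sigma$ and $g_0(p) \in H_\tau$, then $\dim\tau \leq \dim\sigma$.
\item[(b)] If moreover $\dim\tau = \dim\sigma$, then for some crossing $x$ from $\sigma$ to $\tau$ and some $u',v \in Q(R)$,
\[
\kappa_\sigma(p) = (e_x(u'),v) \,, \qquad \kappa_\tau(g_0(p)) = (u',e'_x(v)) \,.
\]
\item[(c)] For the crossings $x$ from a fixed $\sigma$, the sets $e_x(Q(R))$ are disjoint and lie in the interior of $Q(1/R)$. The same is true of the sets $e'_x(Q(R))$ for the crossings to a fixed $\tau$.
\end{enumerate}
Up to the action of $\Gamma$, only finitely many pairs $(\sigma,\tau)$ have $\tilde f(O_\sigma) \cap O_\tau \neq \emptyset$, so it suffices to consider one pair with $\dim\sigma \leq \dim\tau$. If $p \in H_\sigma$ and $g_0(p) \in H_\tau$, then by \eqref{squeeze} the point $\Phi_s(p)$ is close to $\sigma$ and its image under $\tilde f$ is close to $\tau^*$. By compactness, for small $s$ it lies in any prescribed neighborhood of $\sigma \cap \tilde f^{-1}(\tau^*)$. Lemma~\ref{productlem} and \eqref{cubes} now give (a) and (b). For (c), note that $\kappa_\sigma(x) = (a_x^{-1}(0),0)$. So as $s \to 0$ the sets $a_x^{-1}(E_{\tau,s}(Q(R)))$ shrink to distinct points, and the injective map $E_{\sigma,s}$ then moves them close to $0$. The argument for $e'_x$ is the same, using $\kappa_\tau(\tilde f(x)) = (0,a'_x(0))$.

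Fix such an $s$. Let $\vartheta_\sigma$ and $\vartheta'_\tau$ be given by Lemma~\ref{cubelem} for the two families in (c). If a family is empty or the dimension is zero, take the identity. We choose $\vartheta_\sigma$ constant on $\Gamma$-orbits and $\vartheta'_\tau$ constant on $\delta_\lambda\Gamma$-orbits. For any such map $\vartheta$ let $\vartheta[t](u) \defl t\vartheta(u/t)$ for $0 < t \leq 1$, and $\vartheta[0] \defl \id$. These homeomorphisms are supported in $Q(1/R)$, and they and their inverses are Lipschitz jointly in $(u,t)$. Let $0 \leq \beta \leq 1$ be Lipschitz, equal to $1$ on $Q(1/R)$ and supported in $Q(2/R)$. In the charts $\kappa_\sigma$ and $\kappa_\tau$ respectively, define
\[
\Theta(u,v) \defl \bigl(\vartheta_\sigma[\beta(v)](u),v\bigr) \,, \qquad \Theta'(u,v) \defl \bigl(u,\vartheta'_\tau[\beta(u)](v)\bigr) \,.
\]
By \eqref{cubes} this gives bi-Lipschitz homeomorphisms $\Theta,\Theta'$ of $\He^n$ that preserve every handle. Our map is
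\[
g \defl \Theta' \circ g_0 \circ \Theta^{-1} \,.
\]
It is $\lambda$-equivariant and $L$-bi-Lipschitz for some $L = L(\lambda) \geq 1$, and it satisfies (a).

Suppose that $p \in H_\sigma$ and $g(p) \in H_\tau$ with $\dim\sigma = \dim\tau = j$. Write $\kappa_\sigma(p) = (u,v)$ and $\kappa_\tau(g(p)) = (u',v')$. By (b),
\[
u = \vartheta_\sigma[\beta(v)](e_x(u')) \,, \qquad v' = \vartheta'_\tau[\beta(u')](e'_x(v)) \,,
\]
and so $u,v' \in Q(1/R)$ by (c). Suppose in addition that $g^{-1}(p)$ and $g^2(p)$ lie in handles of index $j$. The same conclusion for the previous and the next step gives $v,u' \in Q(1/R)$. Then $\beta(v) = \beta(u') = 1$, that is,
\begin{equation}
\label{regular}
u = \vartheta_\sigma(e_x(u')) \,, \qquad v' = \vartheta'_\tau(e'_x(v)) \,.
\end{equation}
Here $u \mapsto u'$ is a similarity of ratio $4R^2m_\sigma^{1/j}$ and $v \mapsto v'$ is a similarity of ratio $(4R^2)^{-1}(m'_\tau)^{-1/(N-j)}$, where a factor of dimension zero is omitted. By \eqref{count} both ratios lie between $C^{-1}$ and $C\lambda^{1/\alpha_n}$.

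For almost every $p$, each point $p_i \defl g^i(p)$, $i \in \Z$, lies in exactly one handle and is a point of differentiability of $g$. The indices of these handles form a nonincreasing sequence in $\{0,\dots,N\}$. Hence for all but at most $3N$ values of $i$, the points $p_{i-1},p_i,p_{i+1},p_{i+2}$ have the same index. This is an open condition, so $g$ is given by \eqref{regular}, with one crossing $x$, in a neighborhood of such a point $p_i$. The uniform bounds on the charts yield
\[
\|Dg(p_i)\| \leq C_0\lambda^{1/\alpha_n} \,, \qquad \|Dg(p_i)^{-1}\| \leq C_0 \,,
\]
with $C_0 \geq 1$ independent of $\lambda$. For the remaining $i$ both norms are at most $L$. The chain rule bounds the differentials of the Lipschitz maps $g^{k}$ and $g^{-k}$ almost everywhere, and the proposition follows with $C_\lambda = L^{3N}$.
\end{proof}

\subsection{The conjugacy}

Since $g$ contracts only at the rate $C_0$, a comparatively small dilation turns a high iterate of $g$ into an expanding map.

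\begin{proof}[Proof of Theorem~\ref{homeothm}]
Choose $\lambda \geq 2$ with $C_0^3\lambda^{1/\alpha_n} < \lambda^{1/\alpha}$, and let $g$ be given by Proposition~\ref{mainprop}. For $k \in \N$ put
\[
m \defl \lceil 2C_\lambda C_0^k \rceil \,, \qquad \Lambda \defl m\lambda^k \,, \qquad G \defl \delta_m \circ g^k \,.
\]
By \eqref{dilation}, $\Lip(G) \leq 9C_\lambda^3(C_0^3\lambda^{1/\alpha_n})^k$. We can therefore fix $k$ so large that
\begin{equation}
\label{expanding}
\Lip(G) \leq \lambda^{k/\alpha} \leq \Lambda^{1/\alpha} \,, \qquad \Lip(G^{-1}) \leq \tfrac12 \,.
\end{equation}
As $G$ is $\Lambda$-equivariant, $D \defl \sup_p d_\cc(G(p),\delta_\Lambda(p))$ is finite. The maps $h_i \defl \delta_\Lambda^{-i} \circ G^i$ satisfy $d_\cc(h_{i+1}(p),h_i(p)) \leq D\Lambda^{-i-1}$. So they converge uniformly to a continuous map $h$ with
\[
d_\cc(h(p),p) \leq D \,, \qquad h \circ G = \delta_\Lambda \circ h \,.
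\]
In particular, for all $p,q$ and $i \geq 0$,
\begin{equation}
\label{compare}
\bigl|\Lambda^i d_\cc(h(p),h(q)) - d_\cc(G^i(p),G^i(q))\bigr| \leq 2D \,.
\end{equation}

If $d_R(p,q) \leq \Lambda^{-i/\alpha}$, then $d_R(G^i(p),G^i(q)) \leq 1$ by \eqref{expanding}. Thus $d_\cc(G^i(p),G^i(q)) \leq C$, and \eqref{compare} gives $d_\cc(h(p),h(q)) \leq (C+2D)\Lambda^{-i}$. Taking $i$ maximal, we obtain
\[
d_\cc(h(p),h(q)) \leq (C+2D)\Lambda\, d_R(p,q)^\alpha \qquad \text{if } d_R(p,q) \leq 1 \,.
\]
Conversely, if $d_\cc(h(p),h(q)) \leq \Lambda^{-i}$, then $d_R(G^i(p),G^i(q)) \leq 1+2D$ by \eqref{compare}, and hence $d_R(p,q) \leq (1+2D)2^{-i}$. So $h$ is injective and its inverse is locally H\"older continuous. The image of $h$ is open by invariance of domain, and it is closed because $h$ is proper. Thus $h$ is a homeomorphism of $\He^n$. Since $d_R$ is locally bi-Lipschitz equivalent to the Euclidean metric, the theorem follows.
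\end{proof}

\section{H\"older maps at the critical exponent}
\label{holdersec}

Until the last subsection, $\alpha = \alpha_n$ and $F : \R^{n+1} \to (\He^n,d_\cc)$ is $\alpha$-H\"older. A map on the unit ball is first extended by composing it with the nearest point projection. Constants may now depend on the H\"older constant of $F$.

\subsection{Bounded Jacobians}

Let $F_\epsilon$ be the coordinatewise convolution of $F$ with a standard mollifier at scale $\epsilon$, and let $\mathbf F(a,\epsilon) \defl F_\epsilon(a)$. As in \cite{HMS,HS}, we have
\begin{equation}
\label{mollify}
|\mathbf F^* dw_i| \leq C\epsilon^{\alpha-1} \,, \qquad |\mathbf F^*\theta| \leq C\epsilon^{2\alpha-1} \,.
\end{equation}
Indeed, mollification commutes with left translations because they are affine, so we may assume $F(a) = 0$. Then the $w$-components of $F$ are $O(\epsilon^\alpha)$ and the $z$-component is $O(\epsilon^{2\alpha})$ on the ball of radius $\epsilon$ about $a$, and \eqref{mollify} follows. Since $(n+1)\alpha > n$, for every ball $B \subset \R^{n+1}$ and every smooth $(n-1)$-form $\beta$ we get
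\begin{equation}
\label{boundary}
\lim_{\epsilon \to 0} \int_{\partial B} F_\epsilon^*(\theta \wedge \beta) = 0 \,.
\end{equation}

For $\eta \in \cP$ the form $\theta \wedge \eta$ is closed, and $\mathbf F^*(\theta \wedge \eta)$ is bounded because $(n+2)\alpha = n+1$. Stokes' theorem on $\R^{n+1} \times [\epsilon',\epsilon]$ gives, for $\chi \in C_c^\infty(\R^{n+1})$,
\begin{equation}
\label{rate}
\Bigl|\int \chi\, F_\epsilon^*(\theta \wedge \eta) - \int \chi\, F_{\epsilon'}^*(\theta \wedge \eta)\Bigr| \leq C\epsilon\,|\eta|\,\|d\chi\|_{L^1} \,.
\end{equation}
So there is a function $J_F \in L^\infty(\R^{n+1},\cP^*)$ such that $F_\epsilon^*(\theta \wedge \eta)$ converges to $\langle J_F,\eta \rangle$ weakly$^*$ in $L^\infty$. Since $F_\epsilon \to F$ locally uniformly, it follows that
\begin{equation}
\label{pullback}
\lim_{\epsilon \to 0} \int_B F_\epsilon^*(\theta \wedge \eta) = \int_B \langle J_F,\eta \circ F \rangle \, d\cL^{n+1}
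\end{equation}
for every ball $B$ and every continuous map $\eta : \He^n \to \cP$. By \eqref{rate}, if $F_k \to F$ locally uniformly with bounded H\"older constants, then $J_{F_k} \to J_F$ weakly$^*$. Our aim is to show that $J_F = 0$. For $n=1$, the reduction to left-invariant forms also appears in \cite{BKP}.

The next lemma is a version of the known integrability of the degree of H\"older maps, compare \cite[Lemma~2.4]{Z}. We write $\mathrm{vol}$ for the volume form of $\R^{n+1}$.

\begin{lem}
\label{degreelem}
Let $P : \R^N \to \R^{n+1}$ be smooth and let $B$ be a closed ball. There is a function $\rho \in L^1(\R^{n+1})$, vanishing outside $P(F(B))$, such that for all smooth $g$,
\[
\lim_{\epsilon \to 0} \int_B (P \circ F_\epsilon)^*(g\,\mathrm{vol}) = \int g\rho \, d\cL^{n+1} \,.
\]
\end{lem}

\begin{proof}
The integral on the left equals $\int g\rho_\epsilon$, where $\rho_\epsilon$ is the degree function of $P \circ F_\epsilon$ on $B$. The form $g\,\mathrm{vol}$ is closed. By Stokes' theorem, $\int g(\rho_\epsilon - \rho_{\epsilon'})$ is therefore, up to sign, the integral of $(P \circ \mathbf F)^*(g\,\mathrm{vol})$ over $\partial B \times [\epsilon',\epsilon]$. Taking the supremum over $|g| \leq 1$ and using \eqref{mollify}, we get for $\epsilon' < \epsilon \leq 1$,
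\[
\|\rho_\epsilon - \rho_{\epsilon'}\|_{L^1} \leq C\int_{\epsilon'}^\epsilon t^{(n+1)(\alpha-1)} \, dt \leq C'\epsilon^{1/(n+2)} \,.
\]
So $\rho_\epsilon$ converges in $L^1$, and its support lies in shrinking neighborhoods of $P(F(B))$.
\end{proof}

\begin{lem}
\label{nulllem}
\begin{enumerate}
\item If $\cH^{n+2}(E) = 0$, then $J_F = 0$ almost everywhere on $F^{-1}(E)$.
\item If $B$ is a closed ball and $\pi(F(B))$ is an $\cH^{n+1}$-null subset of $\R^{2n}$, then $\int_B J_F \, d\cL^{n+1} = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) it suffices to treat $\langle J_F,\eta \rangle$ with $\eta = dx_1 \wedge \dots \wedge dx_n$ in linear symplectic coordinates. The map $P(x,y,z) \defl (z - \frac12 x \cdot y,\, x)$ satisfies $P^*\mathrm{vol} = \theta \wedge \eta$. For $p = (x,y,z)$ and $p' = (x',y',z')$ we have
\[
P(pp') = P(p) + P(p') - (y \cdot x',0) \,,
\]
which is a volume preserving affine function of $P(p')$. So $P(\B(p,r))$ has volume $cr^{n+2}$, and $P(E)$ lies in a Borel null set $E'$. By \eqref{pullback} and Lemma~\ref{degreelem}, the image under $P \circ F$ of the signed measure $\langle J_F,\eta \rangle\cL^{n+1}|_B$ is absolutely continuous. Hence $\langle J_F,\eta \rangle$ has integral zero over $B \cap (P \circ F)^{-1}(E')$. As this holds for every ball $B$, (1) follows.

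For (2) let $\eta \in \cP$ and write $\eta = d\beta$ for a form $\beta$ on $\R^{2n}$ with linear coefficients. The form $d\theta \wedge \beta = -\omega \wedge \beta$ is closed, so it equals $d\phi$ for a polynomial $n$-form $\phi$ on $\R^{2n}$. Then $\theta \wedge \eta = d\phi - d(\theta \wedge \beta)$, and \eqref{boundary} gives
\[
\int_B \langle J_F,\eta \rangle \, d\cL^{n+1} = \lim_{\epsilon \to 0} \int_B F_\epsilon^* d\phi \,.
\]
Powers of linear functions span the polynomials, so $\phi$ is a linear combination of forms $l^m \, dw_{i_1} \wedge \dots \wedge dw_{i_n}$ with $l$ linear in $w$. The differential of such a form is $P^*(g\,\mathrm{vol})$ for a polynomial $g$ and $P = (l,w_{i_1},\dots,w_{i_n})$. By assumption $P(F(B))$ is a null set, so the limit vanishes by Lemma~\ref{degreelem}.
\end{proof}

\subsection{A Liouville theorem}

An endomorphism $A$ of $\R^{2n}$ acts on constant forms as the derivation $A \cdot \eta \defl \sum_i dw_i \wedge \iota_{Ae_i}\eta$. On $n$-forms, the eigenvalues of this action are sums of $n$ eigenvalues of $A$. For a smooth function $u$ on $\He^n$ define a vector $V_u(p) \in \R^{2n}$ and an endomorphism $A_u(p)$ by
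\[
\omega(V_u,v) = W_vu \,, \qquad \omega(A_uv,v') = W_vW_{v'}u \,.
\]
Thus $A_uv = W_vV_u$. The commutation relations say that $A_u \cdot \omega = (Zu)\,\omega$, and so $A_u$ preserves $\cP$. For $\eta \in \cP$, contracting $\omega \wedge \eta = 0$ with $V_u$ gives $(du - Zu\,\theta) \wedge \eta = d\theta \wedge \iota_{V_u}\eta$. Hence
\begin{equation}
\label{rumin}
d\bigl(u\eta - \theta \wedge \iota_{V_u}\eta\bigr) = \theta \wedge \cD(u,\eta) \,, \qquad \cD(u,\eta) \defl (Zu)\,\eta + A_u \cdot \eta \,.
\end{equation}
This is Rumin's second order differential \cite{Ru} of $u\eta$. The operator $\cD(\cdot,\eta)$ is left-invariant and homogeneous of degree two under dilations.

The next proposition says that a positive cycle with constant orientation is vertical. Related statements are the blow-up theorem of \cite{FSSC} and the constancy theorem of \cite{V}. Here the orientation need not be that of a plane, and nothing is assumed about the support.

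\begin{prop}
\label{liouvilleprop}
Let $\nu$ be a nonnegative Radon measure on $\He^n$ and let $0 \neq \xi \in \cP^*$. If
\begin{equation}
\label{cycle}
\int \langle \xi,\cD(u,\eta) \rangle \, d\nu = 0 \qquad \text{for all } u \in C_c^\infty(\He^n) \text{ and } \eta \in \cP \,,
\end{equation}
then $\nu = \nu_0 \otimes \cL^1$ for a Radon measure $\nu_0$ on $\R^{2n}$.
\end{prop}

\begin{proof}
We have to show that $Z\nu = 0$. Averages of left translates of $\nu$ also satisfy \eqref{cycle}, so we may assume that $\nu$ has a smooth density $f \geq 0$. The formal adjoint of $W_vW_{v'}$ is $W_{v'}W_v = W_vW_{v'} - \omega(v,v')Z$. Integration by parts thus replaces $A_u$ with $A_f - (Zf)\id$ and $Zu$ with $-Zf$. Let $\cA$ be the linear span of the endomorphisms $A_f(p)$, $p \in \He^n$. There is a linear function $\zeta$ on $\cA$ with $A \cdot \omega = \zeta(A)\,\omega$, and $\zeta(A_f) = Zf$. Since $\id \cdot\, \eta = n\eta$, condition \eqref{cycle} becomes
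\begin{equation}
\label{eigen}
\langle \xi,A \cdot \eta \rangle = (n+1)\,\zeta(A)\langle \xi,\eta \rangle \qquad \text{for all } A \in \cA \text{ and } \eta \in \cP \,.
\end{equation}

Suppose that $Zf$ is not identically zero, so that $\zeta \neq 0$. Let $I \defl \{v : W_vf \equiv 0\}$. The commutation relations imply $I \subset I^\omega$. Let $S$ be a complement of $I$ in $I^\omega$. We claim that for some $A \in \cA$ the quadratic form $v \mapsto \omega(Av,v)$ is positive definite on $S$. Otherwise $S \neq 0$, and we can separate the linear space of these forms from the open cone of positive definite forms. This gives linearly independent vectors $v_1,\dots,v_m \in S$, $m \geq 1$, with $\sum_i \omega(Av_i,v_i) = 0$ for all $A \in \cA$. In other words,
\[
W_{v_1}^2f + \dots + W_{v_m}^2f = 0 \,.
\]
This operator is a sub-Laplacian on the Carnot subgroup generated by the $W_{v_i}$. By the Liouville theorem $f$ is constant on the left cosets of this subgroup. So $v_1 \in I \cap S$, a contradiction.

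Positive definiteness is an open condition, so we can choose $A$ as in the claim with $\zeta \defl \zeta(A) \neq 0$. For $v' \in I$ and any $v$ we have $\omega(Av,v') = 0$. Thus $A$ takes values in $I^\omega$ and induces $0$ on $\R^{2n}/I^\omega$. The identity
\[
\omega(Av,v') + \omega(v,Av') = \zeta\,\omega(v,v')
\]
then shows that $A = \zeta\id$ on $I$. It also shows that $A - \frac\zeta2\id$ induces an infinitesimally symplectic map on $I^\omega/I$. The flow of this map preserves its quadratic form $\omega(Av,v)$, which is positive definite, so its eigenvalues are purely imaginary. Altogether, every eigenvalue of $A$ has real part $0$, $\frac\zeta2$ or $\zeta$. A sum of $n$ of them cannot equal $(n+1)\zeta$. But by \eqref{eigen} this number is an eigenvalue of $A$ on $\cP$, a contradiction.
\end{proof}

\subsection{Blow-up}

\begin{prop}
\label{vanishprop}
$J_F = 0$ almost everywhere.
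\end{prop}

\begin{proof}
Otherwise there is a closed ball $B$ with $\int_B J_F \neq 0$. Consider the image measures
\[
\mu \defl F_\#(\cL^{n+1}|_B) \,, \qquad T \defl F_\#(J_F\,\cL^{n+1}|_B) \neq 0 \,.
\]
Then $T = \xi\mu$ for a bounded Borel map $\xi$ with values in $\cP^*$. If the support of $u \in C_c^\infty(\He^n)$ misses $F(\partial B)$, then \eqref{pullback}, \eqref{rumin} and Stokes' theorem give
\begin{equation}
\label{Tcycle}
\int \langle \xi,\cD(u,\eta) \rangle \, d\mu = 0 \qquad \text{for all } \eta \in \cP \,.
\end{equation}

H\"older continuity implies $\mu(\B(p,r)) \geq cr^{n+2}$ for $p \in F(B)$ and $r \leq 1$. Let $E$ be the set of points with $\limsup_{r \to 0} r^{-n-2}\mu(\B(p,r)) = \infty$. Since $\mu$ is finite, $\cH^{n+2}(E) = 0$ by the $5r$-covering lemma. Also $\cH^{n+2}(F(\partial B)) = 0$, because $n/\alpha < n+2$. By Lemma~\ref{nulllem}(1), the variation $|T|$ vanishes on both sets. At each $p \in F(B) \setminus E$ the ratio $\mu(\B(p,5r))/\mu(\B(p,r))$ is bounded. So the usual proof of Lebesgue's differentiation theorem shows that $\mu$-almost every such $p$ is a Lebesgue point of $\xi$.

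Therefore the Lebesgue points $p \notin E \cup F(\partial B)$ with $\xi(p) \neq 0$ form a set of positive $|T|$-measure, and $|J_F|$ has positive integral over its preimage in $B$. Choose in this preimage a Lebesgue point $a$ of $J_F$ with $J_F(a) \neq 0$. It lies in the interior of $B$. Put $p \defl F(a)$ and
\[
D_r(q) \defl \delta_{r^{-\alpha}}(p^{-1}q) \,, \qquad F^r(b) \defl D_r(F(a+rb)) \,, \qquad \mu_r \defl r^{-n-1}(D_r)_\#\mu \,.
\]
The maps $F^r$ have the same H\"older constant as $F$, and the measures $\mu_r$ are locally uniformly bounded because $p \notin E$. Along a sequence $r \to 0$, the maps converge locally uniformly to an $\alpha$-H\"older map $\hat F$ and the measures converge weakly to a Radon measure $\nu$. Since $(n+2)\alpha = n+1$, we have $J_{F^r}(b) = J_F(a+rb)$, and hence
\begin{equation}
\label{constant}
J_{\hat F} \equiv J_F(a) \neq 0 \,.
\end{equation}

For any $u \in C_c^\infty(\He^n)$ and small $r$, we may use $u \circ D_r$ in \eqref{Tcycle}. As $\cD$ is left-invariant and homogeneous and $p$ is a Lebesgue point, the limit $\nu$ satisfies \eqref{cycle} with the constant $\xi(p)$. Proposition~\ref{liouvilleprop} gives $\nu = \nu_0 \otimes \cL^1$.

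The measure $\mu_r$ is the image under $F^r$ of Lebesgue measure on $(B-a)/r$, and these sets exhaust $\R^{n+1}$. So $\nu(\B(q,t)) \geq ct^{n+2}$ for all $q$ in the image of $\hat F$ and all $t > 0$. The ball $\B(q,t)$ meets vertical lines in sets of length at most $Ct^2$, and therefore
\[
\nu_0(\{w : |w - \pi(q)| \leq t\}) \geq c't^n \,.
\]
As $\nu_0$ is locally finite, $\pi(\hat F(B))$ has finite $\cH^n$-measure. Lemma~\ref{nulllem}(2), applied to $\hat F$, now contradicts \eqref{constant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criticalthm}]
Expand $d\phi$ in the coframe $dw_1,\dots,dw_{2n},\theta$. The part without $\theta$ has degree $n+1$, so it equals $\omega \wedge \beta$ for a smooth $(n-1)$-form $\beta$. Then $d(\phi + \theta \wedge \beta) = \theta \wedge \eta$, where $\eta$ involves only the $dw_i$. Differentiating once more gives $\omega \wedge \eta = 0$, so $\eta$ takes values in $\cP$. By \eqref{boundary}, \eqref{pullback} and Proposition~\ref{vanishprop},
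\[
\lim_{\epsilon \to 0} \int_{S^n} F_\epsilon^*\phi = \lim_{\epsilon \to 0} \int_{\B^{n+1}(0,1)} F_\epsilon^*(\theta \wedge \eta) = 0 \,.
\]

Suppose that $F$ is injective on $S^n$. Extending and smoothing the inverse, we find a smooth map $P : \R^N \to \R^{n+1}$ with $|P(F(a)) - a| < \frac14$ on $S^n$. Let $\phi_0$ be an $n$-form on $\R^{n+1}$ such that $d\phi_0$ has integral $1$ and is supported in $\B^{n+1}(0,\frac12)$. For small $\epsilon$ the map $P \circ F_\epsilon$ has degree $1$ over this ball. So $\int_{S^n} F_\epsilon^*P^*\phi_0 = 1$, which contradicts the first part.
\end{proof}

\subsection{Factorization through a tree}

\begin{proof}[Proof of Theorem~\ref{treethm}]
Let $\gamma : S^1 \to X$ be Lipschitz. Since $H_1^{\Lip}(X) = 0$, it bounds a finite sum of Lipschitz $2$-simplices. Composed with $\varphi$ and parameterized on the disc, each of them is a $\frac23$-H\"older map into $\He^1$. By Young's continuity theorem, the limit in Theorem~\ref{criticalthm} is the Riemann-Stieltjes integral along the boundary curve. Summing over the simplices, we obtain
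\begin{equation}
\label{loops}
\int_{S^1} g_1 \circ \varphi \circ \gamma \, d(g_2 \circ \varphi \circ \gamma) = 0
\end{equation}
for smooth functions $g_1,g_2$ on $\R^3$. By approximation this extends to functions that are locally Lipschitz in the Euclidean sense.

The smooth embedding $\iota(p) \defl (1+|p|^2)^{-1/2}p$ is Lipschitz from $(\He^1,d_\cc)$ to Euclidean $\R^3$, because its differential has norm at most $(1+|p|^2)^{-1/2}$ and $|W_v(p)| \leq (1+|p|^2)^{1/2}|v|$. By \eqref{loops} and Theorem~\ref{zustthm}(2), the H\"older map $\iota \circ \varphi$ has Property~(T). As $\iota$ is injective, so does $\varphi$, and Theorem~\ref{zustthm}(1) completes the proof.
\end{proof}

We close with the consequence for planar maps. The equivalence below is in \cite[Theorem~1.2]{Z} for $\alpha > \frac23$.

\begin{cor}
\label{planarcor}
Let $X$ be as in Theorem~\ref{treethm} and let $\varphi : X \to \R^2$ be $\alpha$-H\"older with $\alpha \geq \frac23$. Then Property (T) for $\varphi$ is equivalent to $\int_{\R^2} \w_{\varphi \circ \gamma} = 0$ for every Lipschitz loop $\gamma$ in $X$. For each $\frac12 < \alpha < \frac23$ this equivalence fails.
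\end{cor}

\begin{proof}
Property (T) implies the vanishing by Theorem~\ref{zustthm}(3). Conversely, if the integrals vanish, then
\[
z(x) \defl \frac12\int \omega(\varphi \circ \gamma,d(\varphi \circ \gamma))
\]
does not depend on the Lipschitz curve $\gamma$ from a base point to $x$. By quasi-convexity and Young's estimate,
\begin{equation}
\label{lift}
\bigl|z(x') - z(x) - \tfrac12\omega(\varphi(x),\varphi(x'))\bigr| \leq Cd_X(x,x')^{2\alpha} \,.
\end{equation}
So $(\varphi,z) : X \to \He^1$ is $\alpha$-H\"older. Now \eqref{loops} for this map and Theorem~\ref{zustthm}(2) give Property~(T) for $\varphi$.

For $\frac12 < \alpha < \frac23$, let $(\varphi,z)$ be the restriction of the homeomorphism $h$ from Theorem~\ref{homeothm} to a closed ball $X \subset \R^3$. It satisfies \eqref{lift}, and summing this over fine partitions of a Lipschitz loop $\gamma$ shows that $\int \w_{\varphi \circ \gamma} = 0$. On the other hand, take a circle in the interior of $h(X)$ parallel to the $w$-plane, and approximate its preimage by a Lipschitz loop $\gamma$. Then $\w_{\varphi \circ \gamma} \neq 0$ on a nonempty open set, so Property~(T) fails by Theorem~\ref{zustthm}(3).
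\end{proof}

\end{document}
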